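\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Eig}{Eig}
\DeclareMathOperator{\rk}{rk}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
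\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Fr}{\mathrm{Fr}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
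\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[Hecke eigenforms in arbitrary ramification]{Hecke eigenforms and Langlands parameters in arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hecke module of compactly supported automorphic functions on $\GL_n$ over a global function field, at every level. It is the space of sections, over the derived stack of global Langlands parameters, of the $!$-pullback of the sheaves given by the local Langlands correspondence. This proves the function-theoretic case of a conjecture of Zhu for $\GL_n$ with $\Ql$-coefficients. Wild ramification and reducible parameters are included. As an application, we express the space of Hecke eigenforms, for every system of eigenvalues, through the Grothendieck group of a global analogue of a Springer fiber.
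\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be the function field of a curve $X$ over $\FF_q$, which we take to be smooth, projective and geometrically connected, and let $G=\GL_n$. For a compact open subgroup $K\subset G(\AA)$, the set $G(F)\backslash G(\AA)/K$ classifies vector bundles with level structure, and each Hecke operator turns it into a directed graph \cite{Lor13}. Kashyap and Zveryk \cite{KZ26a,KZ26b} described the cusp of these graphs in the presence of ramification. For $\PGL_2$ they deduced the dimensions of all but finitely many eigenspaces of a Hecke operator.

Every such eigenspace is dual to a quotient of the space $C_c(G(F)\backslash G(\AA)/K)$ of finitely supported functions. The underlying problem is therefore to describe this space as a module over all Hecke operators, the ramified ones included. Zhu \cite{Zhu20} conjectured an answer in terms of coherent sheaves on the stack of Langlands parameters. We prove that this answer is correct for $\GL_n$.

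\subsection{Main results}

Fix a nonempty finite set $S$ of places, and put $U=X\setminus S$. Let $E=\Ql$, where $\ell\nmid 2q$. Let $\Loc$ be the derived stack over $E$ of $n$-dimensional representations of the Weil group $W$ of $U$. Let $\Loc_v$ be its local analogue, and let
\[
\res:\Loc\longrightarrow\prod_{v\in S}\Loc_v
\]
be the restriction map. The local Langlands correspondence in families gives a sheaf $\fA_v$ on $\Loc_v$ with a smooth action of $G(F_v)$. Its cuspidal Jacquet modules are the coherent Springer sheaves. We construct it in Section \ref{s:local}. Our main result is the following (Theorem \ref{t:main}).

\begin{theorem}\label{t:intro_main}
Let $K=\prod_vK_v$, where $K_v\subset G(F_v)$ is any compact open subgroup for $v\in S$, and $K_v=G(\cO_v)$ otherwise. There is an isomorphism
\[
C_c\bigl(G(F)\backslash G(\AA)/K,\,E\bigr)\simeq\Gamma\bigl(\Loc,\ \res^!(\boxtimes_{v\in S}\,\fA_v^{K_v})\bigr)
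\]
that respects the Hecke algebras at all places. In particular, the complex on the right is concentrated in degree zero.
\end{theorem}

On the right, the Hecke algebra at $v\in S$ acts on $\fA_v^{K_v}$. At the other places it acts by functions of Frobenius, through the Satake isomorphism. For Iwahori level, the statement involves only a dualizing complex.

\begin{corollary}\label{c:intro_iwahori}
Suppose that $K_v$ is an Iwahori subgroup for every $v\in S$. Let $\Loc^{\mathrm{Iw}}$ classify representations of $W$ with, at each $v\in S$, a complete flag that is stable under the local Weil group and has unramified graded pieces. Then
\[
C_c\bigl(G(F)\backslash G(\AA)/K,\,E\bigr)\simeq\Gamma(\Loc^{\mathrm{Iw}},\omega).
\]
\end{corollary}

The proof also computes the eigenspaces. Let $\sigma=\bigoplus_i\sigma_i^{\oplus m_i}$ be a semisimple $n$-dimensional representation of $W$, with the $\sigma_i$ irreducible and distinct. Consider the quiver without loops on the vertices $\sigma_i$ in which the number of arrows $\sigma_i\to\sigma_j$ is the order of vanishing of the partial $L$-function $L^S(s,\sigma_i\otimes\sigma_j^\vee)$ at $s=1$. Let $Z_\sigma$ be its space of representations of dimension $(m_i)$. We will see that a point of $Z_\sigma$ determines a Weil--Deligne representation at each $v\in S$. Let $Y_\sigma$ be the variety of points of $Z_\sigma$ together with a composition series of each of these local representations. We call it the {\bfseries global Springer fiber}.

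Let $\Eig_\sigma(K)$ be the space of all functions on $G(F)\backslash G(\AA)/K$ on which the Hecke operators outside $S$ act with the eigenvalues attached to $\sigma^\vee$. Write $G_0$ for the Grothendieck group of coherent sheaves. We obtain the following (Theorem \ref{t:eigen}).

\begin{theorem}
For every $\sigma$, the space $G_0(Y_\sigma)\otimes E$ is a module over the affine Hecke algebras at the places of $S$. The $K$-invariants of the corresponding smooth representation are dual to $\Eig_\sigma(K)$. In particular, if $K_v$ is an Iwahori subgroup and $\sigma$ has unipotent monodromy at every $v\in S$, then
\[
\dim\Eig_\sigma(K)=\rk G_0(Y_\sigma).
\]
\end{theorem}

No eigenvalue is excluded. For $n=2$ the dimension is locally constant in $\sigma$. For $n=3$ it can jump at the zeros of the zeta function of $X$; see Example \ref{ex:jump}.

The proof of Theorem \ref{t:intro_main} embeds both sides in one Whittaker model and compares the images. On the automorphic side, the image is generated by Eisenstein series. The main difficulty is on the spectral side, since stacks such as $\Loc^{\mathrm{Iw}}$ are not quasi-smooth and their dualizing complexes are unbounded. We have to show that the sections lie in degree zero, embed in the Whittaker model, and are generated by Eisenstein classes. All three facts come from one stratification, by the subrepresentations that the steps of a single local flag generate.

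Theorem \ref{t:intro_main} is the case without legs of \cite[Conjecture 4.49]{Zhu20}, for $\GL_n$ and $\Ql$-coefficients. We do not treat shtukas with legs, integral coefficients, or other groups. The everywhere unramified statement was also conjectured in \cite{AGK20}. For $\GL_n$ it follows from the geometric Langlands theorem of Gaitsgory and Raskin \cite{GR25}, and its spectral side is analyzed for all groups in \cite{GLR26}. With ramification, the case of tori is due to Li-Huerta \cite{LH26}. Over irreducible parameters the statement comes down to the theorem of L.~Lafforgue \cite{Laf02}, which we use; see \cite{LZ18} for the elliptic part for other groups. To our knowledge, the ramified statement was open on a general curve for every $n\ge2$. We do not use the geometric Langlands correspondence.

Several ingredients come from earlier work. The local theory is due to Kazhdan--Lusztig \cite{KL87} and Ben-Zvi--Chen--Helm--Nadler \cite{BCHN24}, from whom we take the passage between $K$-theory and traces. Unramified Eisenstein series were related to equivariant $K$-theory by Schiffmann--Vasserot \cite{SV12}, and zeros of $L$-functions govern the unramified Hall algebra in \cite{KSV17,NSS21}. Weights are used to compute functions on $\Loc$ in \cite{GLiR26}. We resolve the diagonal as in \cite{ES93,Nak01}, and we treat strata by the methods of \cite{AB83,HL20}.

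\subsection*{Overview}
Section \ref{s:notation} fixes notation and lists the arithmetic input.

In Section \ref{s:transition}, we identify the formal neighborhood of a parameter with a stack of fixed points on a stack of quiver representations.

Section \ref{s:strata} contains the main geometric argument, which computes the $K$-group and the trace of the global Springer fiber.

In Section \ref{s:local}, we construct the local sheaves.

In Section \ref{s:eisenstein}, we compare the geometry with Eisenstein series and prove the main theorem.

Section \ref{s:eigen} treats spaces of eigenforms and gives examples.

\section{Stacks of parameters and notation}\label{s:notation}

We keep the notation of the introduction and add the following.
\begin{itemize}
\item $G_v=G(F_v)$, $K^S=\prod_{y\notin S}G(\cO_y)$, and $\bar U=U_{\overline\FF_q}$. A subscript $S$ denotes the product, tensor product or exterior product over $v\in S$.
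\item We fix an isomorphism $E\simeq\mathbb C$. It is used to define weights and $q^{1/2}$.
\item $M=C_c^\infty(G(F)\backslash G(\AA)/K^S,E)$. It is a smooth representation of $G_S$.
\item $W_v$ is the Weil group of $F_v$. The map $\deg:W\to\ZZ$ sends a geometric Frobenius $\Fr_y$ to $\deg y$, and we restrict it to $W_v$. Representations of $W$ and $W_v$ are continuous and finite-dimensional. The {\bfseries twists} of $\rho$ are the representations $\rho z^{\deg}$ with $z\in E^\times$, and $\rho(1)=\rho q^{-\deg}$.
\item $\fP$ is the set of sequences of irreducible representations of $W$ of total dimension $n$. Twisting makes it a disjoint union of tori. Its quotient $\fX$ by permutations is the variety of semisimple representations. The local analogues are $\fP_v$ and $\fX_v$.
\item $\Spec R$ is a connected component of $\fX$, and $\Spec R_v$ is the component of $\fX_v$ into which it maps. Their preimages in $\fP$ and $\fP_v$ are $\Spec A$ and $\Spec A_v$. These four rings are smooth and have trivial Picard groups.
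\item Stacks and fiber products are derived. The functor $\Gamma$ is that of derived sections of ind-coherent sheaves, summed over connected components.
\item $\Fl_v$ is the stack of $n$-dimensional representations of $W_v$ with a filtration whose graded pieces are irreducible. It has a projection $p_v:\Fl_v\to\Loc_v$. We put
\[
\Spr_v=p_{v*}\omega,\qquad \Loc^{\fl}=\Loc\times_{\Loc_S}\Fl_S .
\]
\item Parabolic induction is normalized and is taken from block \emph{lower} triangular subgroups. We fix a generic character $\psi$ of $N(F)\backslash N(\AA)$, where $N$ is the upper unitriangular group. A subscript $\psi$ denotes Whittaker coinvariants at the places under consideration.
\end{itemize}

We use three known results.
\begin{enumerate}[label=(\Alph*)]
\item\label{f:laf} \cite{LRS93,Laf02} Irreducible representations of $W_v$ correspond to cuspidal representations of the groups $\GL_m(F_v)$. Irreducible representations $\rho$ of $W$ correspond to cuspidal automorphic representations $\pi$ unramified outside $S$. At every place, the cuspidal support of $\pi_v$ corresponds to the semisimplification of $\rho|_{W_v}$. Each such $\rho$ is pure of some real weight.
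\item\label{f:del} \cite{Del80} If $V$ is pure of weight $w$, then the weights of $H^1(\bar U,V)$ are at least $w+1$.
\item\label{f:zhu} \cite[Section 3]{Zhu20} The stacks $\Loc$ and $\Loc_v$ are disjoint unions of quotients by $G$ of quasi-smooth affine derived schemes of finite type. Their tangent complexes are given by continuous cohomology of the adjoint representation, shifted by one. The same formula for the tangent complex holds for parameters with values in a parabolic subgroup.
\end{enumerate}
In a family of representations, the kernel of $\deg$ acts locally finitely over $E$, by definition.

\section{Transition between Galois and quiver sides}\label{s:transition}

\subsection{Frobenius-semisimple parameters}

Let $\WW$ be the pro-algebraic group whose representations are those of $W$. The degree extends to a map $\WW\to\Ga$, and we let $\WW'$ be its kernel. Define $\WW_v'\subset\WW_v$ in the same way. Representations of $\WW'_v$ are Frobenius-semisimple Weil--Deligne representations, and $\WW'$ is the global analogue.

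\begin{lemma}\label{l:W'}
The following statements hold, and (i)--(iii) also hold for $W_v$.
\begin{enumerate}[label=(\roman*)]
\item The groups $W$ and $\WW'$ have the same irreducible representations.
\item Let $\Delta=\ker(\deg)$ and let $V$ be a representation of $W$. Then $H^i(\WW,V)=H^i(W,V)$, and $H^i(\WW',V)$ is the generalized $1$-eigenspace of Frobenius on $H^i(\Delta,V)$.
\item The group $\WW'$ has cohomological dimension at most one. If $\rho,\rho'$ are irreducible and $\Ext^1_{\WW'}(\rho,\rho')\ne0$, then $\rho'$ has smaller weight than $\rho$.
\item For a representation $V$ of $\WW_v'$ we have $H^1(\WW'_v,V)=V(-1)_{\WW'_v}$. For a representation $V$ of $\WW'$ there is an exact sequence
\[
H^1(\WW',V)\longrightarrow\bigoplus_{v\in S}H^1(\WW_v',V)\longrightarrow V(-1)_{\WW'}\longrightarrow0,
\]
whose second map is the sum of the projections.
\end{enumerate}
\end{lemma}

\begin{proof}
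The pro-unipotent radical of $\WW$ surjects onto $\Ga$. Hence $\WW'$ and $\WW$ have the same reductive quotient, which gives (i).

The groups $H^i(\Delta,V)$ are finite-dimensional and vanish for $i\ge2$. The universal extension of $H^1(\Delta,V)$ by $V$ has a Frobenius-invariant class, so it comes from an extension of representations of $W$. Thus $H^1(\Delta,-)$ is effaceable on representations of $W$. It follows that $H^i(\Delta,V)=H^i(\bar\Delta,V)$, where $\bar\Delta$ is the Zariski closure of $\Delta$ in $\WW$. We have $\WW/\bar\Delta=D\times\Ga$ and $\WW'/\bar\Delta=D$, where $D$ is the diagonalizable group with character group $E^\times$. Now (ii) follows from the Hochschild--Serre spectral sequence.

Part (iii) follows from (i), (ii) and \ref{f:del}. In the local case we use the formula $H^1(I_v,V)=V(-1)_{I_v}$ for the inertia group $I_v$ instead of \ref{f:del}.

For representations of the Weil groups, (iv) is obtained by taking $D$-coinvariants in this formula and in the exact sequence
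\[
H^1(\bar U,V)\to\bigoplus_{\bar v\in S(\overline\FF_q)}H^1(I_{\bar v},V)\to H^2_c(\bar U,V)=V(-1)_\Delta\to0 .
\]
The result is functorial for maps that are only $\WW'$-linear or $\WW_v'$-linear. Since these subgroups are normal, each of their representations is the cokernel of such a map. All the functors in (iv) are right exact, so the general case follows.
\end{proof}

Fix a closed point $\sigma=\bigoplus_i\sigma_i^{\oplus m_i}$ of $\Spec R$, and put $r=\sum_im_i$ and $H=\prod_i\GL_{m_i}$. By Lemma \ref{l:W'}, the representations of $\WW'$ with constituents among the $\sigma_i$ form a hereditary category whose Ext-quiver is finite and has no oriented cycles. This category is therefore the category of representations of that quiver. The stack of representations of $\WW'$ with semisimplification $\sigma$ is
\[
\cZ=Z_\sigma/H,\qquad Z_\sigma=\bigoplus_{i,j}\Ext^1_{\WW'}(\sigma_i,\sigma_j)\otimes\Hom(E^{m_i},E^{m_j}).
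\]
Grothendieck's formula for $L$-functions and Poincar\'e duality give
\begin{equation}\label{eq:order}
d_{ij}:=\dim\Ext^1_{\WW'}(\sigma_i,\sigma_j)-\delta_{ij}=\operatorname{ord}_{s=1}L^S(s,\sigma_i\otimes\sigma_j^\vee).
\end{equation}

Let $p:\cF\to\cZ$ be the stack of representations with a composition series. It has one component $\cF_a$ for each ordering $a=(\sigma_{a_1},\dots,\sigma_{a_r})$ of the constituents, where $\sigma_{a_1}$ is the subobject. Define $\cF_v\to\cZ_v$ in the same way from $\WW'_v$ and $\sigma|_{W_v}$. These stacks are smooth and the projections are proper. Put
\[
\cY=\cZ\times_{\cZ_S}\cF_S .
\]
This stack is quasi-smooth, and its classical truncation is $Y_\sigma/H$. The group $\Ga=\WW/\WW'=\WW_v/\WW_v'$ acts compatibly on all of these stacks.

\subsection{Traces}

Let $\cX$ be a quasi-smooth quotient stack of finite type with an action of $\Ga$. Let $\phi$ be the action of $1\in\Ga$, and let $\cX^\phi$ be the derived stack of fixed points. Put
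\[
\Tr(\cX)=\Gamma(\cX^\phi,\omega),\qquad \sK(\cX)=G_0(\cX)\otimes E .
\]
We recall the following facts from \cite{BN21,HSS17}; see also \cite{BCHN24}.
\begin{itemize}
\item The complex $\Tr(\cX)$ is the categorical trace of $\phi$ on the ind-completion of $\Coh(\cX)$.
\item The trace is functorial for $\phi$-equivariant exact functors, and is additive in exact triangles of such functors. It commutes with filtered colimits of categories and takes localization sequences to exact triangles.
\item Proper pushforward induces the pushforward of sections of $\omega$. Tensoring with an equivariant vector bundle induces multiplication by the function on $\cX^\phi$ given by the trace of $\phi$ on its fibers.
\end{itemize}
We have $G_0(\cX/\Ga)=G_0(\cX)$ by homotopy invariance \cite{Tho87}. Hence there is a Chern character $\ch:\sK(\cX)\to H^0\Tr(\cX)$, compatible with these operations.

\begin{definition}
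The stack $\cX$ is {\bfseries good} if $\Tr(\cX)$ is concentrated in degree zero and $\ch$ is bijective.
\end{definition}

\begin{lemma}\label{l:diagonal}
Let $\cM$ be a smooth projective scheme with an action of $\Ga$. Suppose that the class of the diagonal in $\sK(\cM\times\cM)$ has the form $\sum_ja_j\boxtimes b_j$. Then
\begin{equation}\label{eq:diagonal}
y=\sum_j\chi(\cM,ya_j)\,b_j\qquad\text{for all }y\in\sK(\cM).
\end{equation}
Moreover, $\cM\times BH'$ is good for every reductive group $H'$, where $\Ga$ acts trivially on $BH'$.
\end{lemma}

\begin{proof}
Formula \eqref{eq:diagonal} says that the diagonal is the kernel of the identity functor. The decomposition of the diagonal also holds $\Ga$-equivariantly. By additivity, the identity of the cohomology of $\Tr(\cM)$ is the sum of the maps induced by the functors $\Gamma(\cM,-\otimes a_j)\otimes b_j$. Each of them factors through $\Tr(\mathrm{pt})=E$. Thus $\Tr(\cM)$ lies in degree zero and is spanned by the $\ch(b_j)$. The class $\ch(y)$ determines the numbers $\chi(\cM,ya_j)$, so $\ch$ is injective. Finally, $\Coh(\cM\times BH')$ is a direct sum of copies of $\Coh(\cM)$.
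\end{proof}

A {\bfseries vector bundle stack} is the total space of a perfect complex of amplitude $[-1,0]$. The next lemma is a version of the semiorthogonal decompositions of \cite{HL20}.

\begin{lemma}\label{l:stratum}
Let $\iota:\cS\to\cX$ be a closed embedding and $\eta:\cS\to\cT$ a map, both $\Ga$-equivariant, with $\cS$ and $\cT$ smooth. Suppose that $B\Gm$ acts on $\cT$, commuting with $\Ga$, so that $\Coh(\cT)$ is graded by weights. Call a complex on a stack over $\cT$ positive (negative) if it is a finite iterated extension of pullbacks of perfect complexes of positive (negative) weight. Assume that
\begin{enumerate}[label=(\alph*)]
\item $\eta$ is a composition of vector bundle stacks attached to positive complexes;
\item the relative tangent complex $T_{\cS/\cX}$ is negative.
\end{enumerate}
Then the kernel of $\sK(\cX)\to\sK(\cX\setminus\cS)$ is $\iota_*\eta^*\sK(\cT)$. If $\cT$ and $\cX\setminus\cS$ are good, then $\cX$ is good and $\iota_*\eta^*$ is injective on $\sK(\cT)$.
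\end{lemma}

\begin{proof}
The functions on the total space of a complex $C$ form the algebra $\operatorname{Sym}C^\vee$. By (a), $\eta_*\cO$ is therefore the sum of $\cO$ and terms of negative weight. The functor $\iota^!\iota_*$ has an exhaustive increasing filtration with graded pieces $\operatorname{Sym}^jT_{\cS/\cX}\otimes-$, $j\ge0$ \cite[Chapter 9]{GRo17}. By (a) and (b), $\eta_*\operatorname{Sym}^jT_{\cS/\cX}$ has negative weights for $j>0$. It follows that for $b,b'\in\Coh(\cT)$ of weights $m\ge m'$ we have
\[
R\Hom(\iota_*\eta^*b,\ \iota_*\eta^*b')=R\Hom(b,b').
\]
This is zero if $m>m'$.

The functor $\eta_*$ is conservative, because locally $\eta$ is composed of affine maps and classifying stacks of vector groups. So $\eta^*\Coh(\cT)$ generates $\Coh(\cS)$. By d\'evissage, $\iota_*\eta^*\Coh(\cT)$ generates the category $\Coh_\cS(\cX)$ of complexes supported on $\cS$. Thus $\Coh_\cS(\cX)$ has a $\phi$-stable semiorthogonal decomposition into the weight summands of $\Coh(\cT)$.

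Localization now gives an exact triangle $\Tr(\cT)\to\Tr(\cX)\to\Tr(\cX\setminus\cS)$ and a compatible exact sequence $\sK(\cT)\to\sK(\cX)\to\sK(\cX\setminus\cS)\to0$. The lemma follows by a diagram chase.
\end{proof}

The filtration by weights presents $\cZ$ as a tower of vector bundle stacks over $BH$. In the same way, $\cF_a$ is a tower over $B\Gm^r$. By the lemma with $\cS=\cX$, both stacks are good, and
\[
\sK(\cZ)=\cO(H)^H,\qquad \sK(\cF)=\prod_aE[z_1^{\pm1},\dots,z_r^{\pm1}].
\]
Here $z_j$ is the multiplicity line of the $j$-th graded piece.

We denote by a hat the completion of an $R$-module at $\sigma$, and also the completion of a $\sK(\cZ)$-module at $1\in H$. The maps $z\mapsto(\sigma_{a_j}z_j^{\deg})_j$ give identifications
\begin{equation}\label{eq:completions}
\widehat R=\widehat\sK(\cZ),\qquad\widehat A=\widehat\sK(\cF).
\end{equation}
The same statements hold for $\cZ_v$, $\cF_v$, $R_v$ and $A_v$.

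\subsection{Formal neighborhoods}

Let $(\cL,\cX)$ be one of the pairs
\begin{gather*}
(\Loc,\cZ),\qquad(\Loc_v,\cZ_v),\qquad(\Fl_v,\cF_v),\\
(\Loc^{\fl},\cY),\qquad(\Fl_v\times_{\Loc_v}\Fl_v,\ \cF_v\times_{\cZ_v}\cF_v).
\end{gather*}

\begin{lemma}\label{l:formal}
The completion of $\cL$ along the locus with the semisimplification of $\sigma$ is isomorphic to the completion of $\cX^\phi$ along the locus where $\phi$ is unipotent on the multiplicity spaces. These isomorphisms respect the maps between the stacks.
\end{lemma}

\begin{proof}
It suffices to treat the first three pairs, since the others are fiber products. So we consider homomorphisms to a parabolic subgroup $Q\subset G$, possibly $Q=G$, and we omit $v$ from the notation. Split $\WW=\WW'\rtimes\Ga$. A fixed point of $\phi$ is a homomorphism from $\WW'\rtimes\ZZ$. Thus the stack of homomorphisms $\WW\to Q$ with the prescribed constituents maps to both completions, by restriction to $W$ and to $\WW'\rtimes\ZZ$.

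Both maps are equivalences on reduced affine test schemes. Indeed, in a family of representations of $W$ with constant semisimplification, Frobenius satisfies a polynomial with constant coefficients. So $W$ acts locally finitely over $E$, and the action extends uniquely to $\WW$. Similarly, a unipotent action of $\ZZ$ extends uniquely to $\Ga$.

Both maps are also isomorphisms on tangent complexes. For the first this is Lemma \ref{l:W'}(ii). For the second, $\Ga$ and $\ZZ$ have the same cohomology with unipotent coefficients. A map of prestacks with deformation theory that has these two properties is an isomorphism \cite[Chapter 1, Section 8]{GRo17}.
\end{proof}

\begin{proposition}\label{p:comparison}\
\begin{enumerate}[label=(\roman*)]
\item The connected components of $\Loc$ and $\Loc_v$ correspond to those of $\fX$ and $\fX_v$, and $p_v$ is proper. Over $\Spec R$ and $\Spec R_v$, the stacks $\Loc$, $\Loc_v$, $\Fl_v$ satisfy $\omega\simeq\cO$, and $\Gamma(\cO)$ equals $R$, $R_v$, $A_v$ respectively.
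\item Over these components, the cohomology groups of $\Gamma(\cL,\omega)$ are finitely generated over $R$, or over $R_v$ in the local cases. Their completions are those of the cohomology groups of $\Tr(\cX)$. This identification respects proper pushforward and, through \eqref{eq:completions}, multiplication by functions.
\end{enumerate}
\end{proposition}

\begin{proof}
The stack $\cZ^\phi$ is affine over $\cZ$ and quasi-smooth. Its cotangent complex is the cone of an endomorphism of a perfect complex, so $\omega\simeq\cO$. Hence $\Tr(\cZ)$ is free of rank one over both $\Gamma(\cZ^\phi,\cO)$ and $\cO(H)^H$. It follows that $\Gamma(\cZ^\phi,\cO)=\cO(H)^H$.

Let $R'$ be the ring $H^0(\cO)$ of a component of $\Loc$. By \ref{f:zhu} and invariant theory, $R'$ is finitely generated, and its closed points are the semisimple representations in that component. The cohomology of a coherent sheaf is finitely generated over $R'$. By Lemma \ref{l:formal} and the theorem on formal functions, the completion of $\Gamma(\Loc,\cO)$ at $\sigma$ is the completion of $\cO(H)^H$ at $1$. In particular, it lies in degree zero.

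The families $\bigoplus_j\sigma_{a_j}z_j^{\deg}$ define a map from $\fX$ to the disjoint union of the $\Spec R'$. It is bijective on closed points and an isomorphism on completed local rings, so it is an isomorphism. In the same way, $\Gamma(\Loc,\omega)$ is an invertible $R$-module that generates $\omega$. Since $R$ has trivial Picard group, $\omega\simeq\cO$.

This argument applies to $\Loc_v$ in every rank, and shows that the irreducible representations form a union of components. Hence $p_v$ is proper and $\Fl_v$ maps to $\fP_v$. The claims about $\Fl_v$ are then checked on completions as above.

For (ii), the stack $\cL$ is proper over $\Loc$ or $\Loc_v$, and $\omega$ is bounded below with coherent cohomology sheaves. This gives finite generation, and the same applies to $\cX^\phi$. The local cohomology of $\Gamma(\cL,\omega)$ at $\sigma$ is the complex of sections of the dualizing complex of the formal completion, and local cohomology determines the completion. So Lemma \ref{l:formal} finishes the proof.
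\end{proof}

The computation of $\Gamma(\Loc,\cO)$ recovers a case of \cite{GLiR26}. From now on, all stacks of parameters are restricted to the components over $\Spec R$ and $\Spec R_v$.

\section{The global Springer fiber}\label{s:strata}

\subsection{Flagged representations}

The stack $\cY$ is a disjoint union indexed by the sequences $(\tau_{v,j})_j$, $v\in S$, of graded pieces of the local composition series. We work with one of these parts at a time.

\begin{definition}
A {\bfseries flagged representation} is a representation $\rho$ of $\WW'$ with constituents among the $\sigma_i$, together with an increasing $\WW_v'$-stable filtration $\Fil^v_\bullet\rho$ for each $v\in S$, whose $j$-th graded piece is either $0$ or $\tau_{v,j}$. Its {\bfseries numerical type} consists of the multiplicities of the $\sigma_i$ and the set of nonzero graded pieces.
\end{definition}

Subrepresentations and quotients are flagged by the induced filtrations. In a family, the multiplicity spaces of the $\sigma_i$ are vector bundles $\cV_i$, and those of the nonzero graded pieces are line bundles $\cL_{v,j}$. A class is {\bfseries tautological} if it lies in the algebra generated by the exterior powers of these bundles and of their duals.

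Let $\rho,\rho'$ be flagged. Put $V=\Hom_E(\rho,\rho')$, and let $V_v\subset V$ consist of the maps that preserve $\Fil^v$. Define
\[
C(\rho,\rho')=\operatorname{fib}\Bigl(R\Gamma(\WW',V)\longrightarrow\bigoplus_{v\in S}R\Gamma(\WW_v',V/V_v)\Bigr).
\]
This complex lies in degrees $0,1,2$ and is exact in each variable. Its $H^0$ is the space of maps that preserve all filtrations. The stack of flagged representations has tangent complex $C(\rho,\rho)[1]$. The stack of extensions of $\rho$ by $\rho'$ is the total space of $C(\rho,\rho')[1]$, because an extension is a $V$-torsor with a reduction to $V_v$ at each $v$.

Fix a place $x\in S$.

\begin{definition}
A nonzero flagged representation $\rho$ is {\bfseries $k$-cyclic} if $\Fil^x_{k-1}\rho=0$ and $\Fil^x_k\rho$ generates $\rho$ under $\WW'$.
\end{definition}

\begin{lemma}\label{l:vanishing}
The space $H^2C(\rho,\rho')$ is dual to the space of $\WW'$-maps $\rho'\to\rho(1)$ that send $\Fil^v_j$ into $\Fil^v_{j-1}$ for all $v$ and $j$. In particular, it vanishes if $\rho'$ is $k$-cyclic and $\Fil^x_{k-1}\rho=0$.
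\end{lemma}

\begin{proof}
By Lemma \ref{l:W'}(iv), $H^2C(\rho,\rho')$ is the quotient of $V(-1)_{\WW'}$ by the images of the $V_v(-1)$. Under the trace pairing, the annihilator of $V_v$ consists of the maps that strictly lower $\Fil^v$. This proves the first claim. In the situation of the second claim, such a map kills $\Fil^x_k\rho'$, which generates $\rho'$.
\end{proof}

\begin{proposition}\label{p:cyclic}
The stack of $k$-cyclic representations of a given numerical type is $\cM\times B\Gm$, where $\cM$ is a smooth projective scheme. The class of the diagonal of $\cM$ is a sum of exterior products of tautological classes.
\end{proposition}

\begin{proof}
The stack is smooth by Lemma \ref{l:vanishing}. Put $\tau=\tau_{x,k}$, and let $\cM$ classify $k$-cyclic representations with an isomorphism $\tau\simeq\Fil^x_k\rho$. Scalars act on $\cL_{x,k}$ with weight one, so the stack is $\cM\times B\Gm$. This splitting is $\Ga$-equivariant, since $\tau$ extends to $\WW_x$.

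The representations of $\WW'$ under consideration are the modules over a finite-dimensional algebra $\Lambda$, because the quiver has no oriented cycles. A point of $\cM$ is a quotient module $\rho$ of $\Lambda\otimes_E\tau$ together with filtrations. The map $\tau\to\rho$ must be $\WW'_x$-linear and land in $\Fil^x_k$. It is then injective, as $\tau$ is irreducible and $\rho\ne0$. The filtrations must be stable and have the prescribed graded pieces. All these conditions are closed in a flag bundle over a Grassmannian. Hence $\cM$ is projective.

Consider $C=C(\rho,\rho')$ on $\cM\times\cM$. Restriction to $\Fil^x_k$ gives a map from $C$ to $R\Gamma(\WW'_x,\End_E\tau)\otimes\cO=\cO$. Let $\cE$ be its cone. At every point we have $H^2C=0$ by Lemma \ref{l:vanishing}. The map $H^0C\to E$ is injective, since $\tau$ generates $\rho$. Therefore $\cE$ is a vector bundle, and it comes with a section $\cO\to\cE$.

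This section vanishes on an affine test scheme exactly when there is a flagged map $\rho\to\rho'$ that is the identity on $\tau$. Such a map is surjective, and is thus an isomorphism of flagged representations. So the zero scheme is the diagonal. Along the diagonal, the fiber of $\cE$ is $H^1C(\rho,\rho)$, the tangent space of $\cM$. Hence the section is regular, and the class of the diagonal is $\sum_j(-1)^j[\wedge^j\cE^\vee]$.

Finally, filter $\rho$ and $\rho'$ by weights in the global term of $C$, and by $\Fil^v$ in the local terms. This shows that $[\cE]=1-[C]$ is an integral combination of $1$ and the classes $\cV_i^\vee\boxtimes\cV_{i'}$ and $\cL_{v,j}^\vee\boxtimes\cL_{v,j'}$. Its exterior powers are then sums of exterior products of tautological classes.
\end{proof}

\subsection{The stratification}

For a point $\rho$ of $\cY$, let $\rho_k$ be the subrepresentation generated by $\Fil^x_k\rho$. Then $\gr_k=\rho_k/\rho_{k-1}$ is zero or $k$-cyclic. This property determines the filtration $\rho_\bullet$. Indeed, it forces $\Fil^x_k\rho\subset\rho_k$, and then $\Fil^x_k\rho$ generates $\rho_k$ by induction on $k$.

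Let $\alpha$ be the list of numerical types of the $\gr_k$. It records the constituents of each $\rho_k$ and the dimensions of the intersections $\rho_k\cap\Fil^v_j$. We attach the following stacks to $\alpha$.
\begin{itemize}
\item $\cZ_\alpha$ is the stack of representations of $\WW'$ with a filtration whose terms have the given constituents. It is smooth, and proper over $\cZ$.
\item $\cB_\alpha$ is the product over $v\in S$ of the local analogues of $\cZ_\alpha$.
\item $\cW_\alpha\subset\cB_\alpha\times_{\cZ_S}\cF_S$ is the stack of pairs of local filtrations in the given relative position. It classifies homomorphisms from the groups $\WW'_v$ to intersections of two parabolic subgroups, so it is smooth.
\item $\cS_\alpha\subset\cZ_\alpha\times_{\cB_\alpha}\cW_\alpha$ is the open substack where each nonzero $\gr_k$ is $k$-cyclic.
\item $\cT_\alpha$ is the product of the stacks of Proposition \ref{p:cyclic} for the nonzero $\gr_k$.
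\end{itemize}
We have maps $\iota:\cS_\alpha\to\cY$ and $\eta:\cS_\alpha\to\cT_\alpha$, which forget the filtration $\rho_\bullet$ and take its associated graded.

Order the finitely many $\alpha$ first by decreasing $\sum_k\dim\rho_k$, and then by increasing $\sum_{k,v,j}\dim(\rho_k\cap\Fil^v_j)$. Break ties arbitrarily. Each $\dim\rho_k$ is lower semicontinuous. Where these dimensions are constant, the dimensions of the intersections are upper semicontinuous. Where both sums are constant, $\alpha$ is locally constant. Hence the points of type at most $\alpha$ form an open substack $\cY_{\le\alpha}$.

\begin{proposition}\label{p:good}
The maps $\iota:\cS_\alpha\to\cY_{\le\alpha}$ and $\eta$ satisfy the assumptions of Lemma \ref{l:stratum}. The stack $\cY$ is good.
\end{proposition}

\begin{proof}
Let $\Gm$ act on $\gr_k$ with weight $-k$. Then $C(\gr_k,\gr_j)$ has weight $k-j$. By Lemma \ref{l:vanishing}, it has no $H^2$ for $j\le k$. The stack $\cS_\alpha$ is built from $\cT_\alpha$ by choosing successively an extension of $\gr_k$ by $\rho_{k-1}$. Each step is therefore the vector bundle stack of the positive complex $C(\gr_k,\rho_{k-1})[1]$. In particular, $\cS_\alpha$ is smooth. The complex $T_{\cS_\alpha/\cY}$ is an iterated extension of the $C(\gr_k,\gr_j)$ with $k<j$, so it is negative.

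On classical truncations, $\iota$ identifies $\cS_\alpha$ with the locally closed substack on which the quotients $\rho/\rho_k$ and $\rho/(\rho_k+\Fil^v_j)$ are locally free with the prescribed ranks and constituents. Its image is closed in $\cY_{\le\alpha}$, so $\iota$ is a closed embedding.

The stack $\cT_\alpha$ is good by Proposition \ref{p:cyclic} and Lemma \ref{l:diagonal}. Induction on $\alpha$ shows that $\cY$ is good.
\end{proof}

\subsection{The local convolution algebra}

A class $\gamma\in\sK(\cF_v\times_{\cZ_v}\cF_v)$ acts on $\sK(\cF_v)$ by $f\mapsto\pr_{1*}(\gamma\cdot\pr_2^*f)$. Convolution of classes corresponds to composition. Let $\sC_v$ be the resulting algebra of operators.

Let $s_k$ exchange the $k$-th and $(k+1)$-st terms of an ordering, together with the variables $z_k$ and $z_{k+1}$. On the component of the ordering $(\tau_j)$, put
\begin{equation}\label{eq:delta}
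\delta_kf=
\begin{cases}
(1+s_k)\bigl(f/(1-z_k/z_{k+1})\bigr),&\tau_k\simeq\tau_{k+1},\\
(1-z_{k+1}/z_k)\,s_kf,&\tau_k\simeq\tau_{k+1}(1),\\
s_kf,&\text{otherwise}.
\end{cases}
\end{equation}
The following computation is of a standard kind; compare \cite{CG97,VV11}.

\begin{lemma}\label{l:steinberg}
The stack $\cF_v\times_{\cZ_v}\cF_v$ is good, and its $\sK$-group maps isomorphically onto $\sC_v$. The algebra $\sC_v$ is generated by the multiplication operators and the $\delta_k$.
\end{lemma}

\begin{proof}
The relative position of two composition series is a permutation $w$. Let $Q,Q'$ be their stabilizers. The stratum $\cW_w$ classifies homomorphisms $\WW_v'\to Q\cap Q'$ with irreducible diagonal blocks. The group $Q\cap Q'$ contains a Levi subgroup of $Q$. So each component of $\cW_w$ is a tower of vector bundle stacks over the classifying stack of a torus, built from the cohomology of subquotients of the nilradical of $\mathfrak q=\operatorname{Lie}Q$. The relative tangent complex of the embedding of $\cW_w$ is a shift of $R\Gamma(\WW'_v,\mathfrak g/(\mathfrak q+\mathfrak q'))$.

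Thus Lemma \ref{l:stratum} applies, with a cocharacter that defines $Q$, when we add the strata by decreasing length. It shows that the stack is good, and that its $\sK$-group is spanned over $\sK(\cF_v)$ by the structure sheaves $[\overline\cW_w]$ of the closures.

If $\tau_k\simeq\tau_{k+1}$, then $\overline\cW_{s_k}$ is a $\mathbb P^1$-bundle over the component of $(\tau_j)$. Otherwise it is the locus where the extension of $\tau_{k+1}$ by $\tau_k$ splits. By Lemma \ref{l:W'}(iv), this locus is a divisor if $\tau_k\simeq\tau_{k+1}(1)$, and the whole component if not. In each case $[\overline\cW_{s_k}]$ acts by $\delta_k$.

If $ws_k$ is longer than $w$, then $\cW_w\times_{\cF_v}\cW_{s_k}=\cW_{ws_k}$ as derived stacks. Indeed, the same identity holds for the classifying stacks of the groups $Q\cap Q'$, and mapping stacks preserve fiber products. So a convolution of the $[\overline\cW_{s_k}]$ along a reduced word for $w$ equals $[\overline\cW_w]$ plus classes supported on shorter strata. These convolutions, one for each $w$, also span the $\sK$-group. Their operators have the form $c_ww+(\text{shorter terms})$, where $c_w$ is a rational function that is nonzero on every component. Such operators are linearly independent over $\sK(\cF_v)$.
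\end{proof}

The product stratification shows that $\sK(\cF_S\times_{\cZ_S}\cF_S)$ acts through $\sC_S=\bigotimes_v\sC_v$.

\subsection{The Whittaker map}

Let $\pr:\cY\to\cZ$ be the projection, and define
\[
\Wh:\sK(\cY)\longrightarrow\Hom_{\sK(\cZ_S)}\bigl(\sK(\cF_S),\sK(\cZ)\bigr),\qquad\Wh(m)(f)=\pr_*(fm).
\]

\begin{proposition}\label{p:injective}
The map $\Wh$ is injective.
\end{proposition}

\begin{proof}
Choose a Levi subgroup of each $\WW'_v$. Define $\cY'$ in the same way as $\cY$, but require the filtrations to be stable only under these subgroups. Then $\cY'$ is a disjoint union of products of flag bundles over $\cZ$. It is smooth and contains $\cY$ as a closed substack.

The line bundles $\cL_{v,j}$ generate $\sK(\cY')$ as an algebra over $\sK(\cZ)$ on each component, and the pushforward pairing on the $K$-theory of a flag bundle is perfect. So if $\Wh(m)=0$, then the image of $m$ in $\sK(\cY')$ is zero. We show that this cannot happen for $m\ne0$.

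Let $\alpha$ be minimal such that $m$ is nonzero on $\cY_{\le\alpha}$. By Lemma \ref{l:stratum}, its restriction is $\iota_*\eta^*y$ for some $y\ne0$. Let $\cY^\circ\subset\cY'$ be the complement of the later strata. Let $\cT'_\alpha$ be the analogue of $\cT_\alpha$ with the weaker condition on the filtrations. As in Proposition \ref{p:cyclic}, we have
\[
\cT_\alpha=\cM\times B\Gm^c,\qquad\cT'_\alpha=\cM'\times B\Gm^c,
\]
where $\cM\subset\cM'$ are smooth and projective and $c$ is the number of nonzero $\gr_k$.

A direct sum of cyclic objects lies in $\cY$ exactly when the filtrations of all its summands are $\WW'_v$-stable, and it then lies in $\cS_\alpha$. Hence the direct sum defines a map $t:\cT'_\alpha\to\cY^\circ$, and the classical preimage of $\cS_\alpha$ is $\cT_\alpha$. Write $\iota':\cS_\alpha\to\cY^\circ$ and $\iota_0:\cT_\alpha\to\cT_\alpha'$ for the embeddings. All four stacks are smooth, so the excess intersection formula \cite{Koc98} gives
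\begin{equation}\label{eq:excess}
t^*\iota'_*\eta^*y=\iota_{0*}\bigl(\lambda_{-1}(\cN^\vee)\,y\bigr).
\end{equation}
Here $\cN$ is the quotient of the normal bundle of $\iota'$, restricted to $\cT_\alpha$, by that of $\iota_0$.

The tangent complexes of $\cT_\alpha$ and $\cT_\alpha'$ are the $\Gm^c$-invariant parts of those of $\cS_\alpha$ and $\cY'$. So all weights $\mu$ of $\cN$ are nonzero. On each component, $\lambda_{-1}(\cN^\vee)$ is the sum of $\prod_\mu(1-z^{-\mu})$ and a nilpotent element of $\sK(\cM)[z_1^{\pm1},\dots,z_c^{\pm1}]$. It is therefore not a zero divisor.

The map $\iota_{0*}$ is injective by \eqref{eq:diagonal}, because tautological classes extend to $\cM'$. Thus \eqref{eq:excess} is nonzero, and so is the image of $m$ in $\sK(\cY')$.
\end{proof}

For each $i$ and $v$, fix a composition series of $\sigma_i|_{\WW'_v}$ whose graded pieces have nondecreasing weights. It exists by Lemma \ref{l:W'}(iii). These series refine every global composition series to a local one, which defines a map $\kappa:\cF\to\cF_S$.

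\begin{proposition}\label{p:generation}
The image of $\Wh$ is spanned by the maps
\begin{equation}\label{eq:generators}
p_*\circ g\circ\kappa^*\circ h,\qquad g\in\sK(\cF),\quad h\in\sC_S,
\end{equation}
where $g$ acts by multiplication.
\end{proposition}

\begin{proof}
Let $p':\cZ'\to\cZ$ be a proper map from a smooth stack, and let $\kappa':\cZ'\to\cB$ be a map over $\cZ_S$ to another smooth stack. For $g\in\sK(\cZ')$ and $\gamma\in\sK(\cB\times_{\cZ_S}\cF_S)$, put
\[
g*\gamma=(p'\times1)_*\bigl(g\cdot(\kappa'\times1)^*\gamma\bigr)\in\sK(\cY).
\]
The pullback is defined because $\kappa'$ has finite Tor-dimension. We regard $\gamma$ as an operator $\sK(\cF_S)\to\sK(\cB)$. By base change,
\[
\Wh(g*\gamma)=p'_*\circ g\circ\kappa'^*\circ\gamma .
\]
Taking $\kappa'=\kappa$, we see that the maps \eqref{eq:generators} lie in the image.

For the converse, take $\kappa':\cZ_\alpha\to\cB_\alpha$ and $\gamma=f\cdot[\overline\cW_\alpha]$ with $f\in\sK(\cF_S)$. Consider a point of the support of $(\kappa'\times1)^*\gamma$. It is a flagged representation $\rho$ with a filtration $\rho'_\bullet$, and the dimensions of the $\rho'_k\cap\Fil^v_j$ are at least those prescribed by $\alpha$. In particular $\Fil^x_k\subset\rho'_k$, so $\rho_k\subset\rho_k'$.

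If $\rho$ lies in $\cY_{\le\alpha}$, our ordering first forces $\rho_k=\rho'_k$, and then forces equality for all the intersections. So over $\cY_{\le\alpha}$ the support is $\cS_\alpha$. Since $\cS_\alpha$ is open in the derived fiber product $\cZ_\alpha\times_{\cB_\alpha}\cW_\alpha$, we get
\[
(g*\gamma)|_{\cY_{\le\alpha}}=\iota_*(gf).
\]
By Proposition \ref{p:cyclic} and \eqref{eq:diagonal}, the products $gf$ span $\eta^*\sK(\cT_\alpha)$. By Lemma \ref{l:stratum} and induction on $\alpha$, the classes $g*\gamma$ span $\sK(\cY)$.

It remains to write $\Wh(g*\gamma)$ in the form \eqref{eq:generators}. List the constituents of each $\gr_k$ by nondecreasing weight, keeping isomorphic ones together, and concatenate these lists to an ordering $a$. By Lemma \ref{l:W'}(iii), the forgetful map $b:\cF_a\to\cZ_\alpha$ is a product of flag bundles, so $b_*b^*=1$. We have $\kappa'b=b'\kappa$, where $b'$ is the forgetful map from a component of $\cF_S$ to $\cB_\alpha$. Therefore
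\[
\Wh(g*\gamma)=p_*\circ b^*g\circ\kappa^*\circ(b'^*\circ\gamma).
\]
The last factor is the operator of the class $(b'\times1)^*\gamma$, so it lies in $\sC_S$.
\end{proof}

The map $p_*$ is explicit. The stack $\cF_a$ is the quotient of a linear subspace of $Z_\sigma$ by a Borel subgroup of $H$. The Koszul complex of this subspace and the Weyl character formula give
\begin{equation}\label{eq:pushforward}
p_*g=\sum_{w}w\Bigl(g\prod_{j<k}(1-z_j/z_k)^{d_{a_ja_k}}\Bigr),\qquad g\in\sK(\cF_a),
\end{equation}
where $w$ runs over the Weyl group of $H$ and the exponents are those of \eqref{eq:order}.

\section{The local sheaves}\label{s:local}

The results of this section are essentially those of \cite{BCHN24}. We give proofs because we need a precise Whittaker normalization.

By \ref{f:laf}, a point $t=(\tau_j)$ of $\Spec A_v$ gives a cuspidal representation of a Levi subgroup of $G_v$. Let $\Pi_t$ be its parabolic induction. These are the fibers of Bernstein's universal family $\Pi_v$, which is a smooth $A_v[G_v]$-module, projective over $A_v$. Put $\cH_v=\End_{G_v}(\Pi_v)$.

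Choose a base point $\tau$ in each twist class. Let $e$ be the number of $z$ with $\tau z^{\deg}\simeq\tau$, and use the coordinate $y(\tau z^{\deg})=z^e$ on this class. This gives coordinates $y_j$ on $\Spec A_v$. We need the following standard facts.
\begin{itemize}
\item \cite{Ren10} The representation $\Pi_v$ is a finitely generated projective generator of a Bernstein block with center $R_v$. If two components of $\Spec A_v$ differ by the exchange $s_k$ of two distinct twist classes, then the corresponding summands of $\Pi_v$ are $s_k$-semilinearly isomorphic.
\item \cite{BK93,Hei11} Consider a component on which equal twist classes are consecutive. The endomorphism algebra of its summand is a tensor product of affine Hecke algebras. It is generated by functions and by an element $T_k$ for each pair of adjacent equal classes. We have $(T_k+1)(T_k-c)=0$ with $c>1$, and $T_k-(c-1)/(1-\vartheta)$ is $s_k$-semilinear, where $\vartheta=(y_k/y_{k+1})^{\pm1}$.
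\item \cite{Zel80,JS83} The module $(\Pi_v)_\psi$ is free of rank one over $A_v$. The fiber $\Pi_t$ is irreducible for general $t$. At a general point of the divisor $\tau_k=\tau_{k+1}(1)$, the fibers $\Pi_t$ and $\Pi_{s_kt}$ are indecomposable of length two, and the generic constituent is a quotient of the first and a subobject of the second. If the weights of the $\tau_j$ are nondecreasing, then the generic constituent of $\Pi_t$ is a quotient.
\end{itemize}
We fix an identification $(\Pi_v)_\psi=A_v$. Then $\cH_v$ acts on $A_v$.

\begin{lemma}\label{l:hecke}
This action is faithful. At every closed point of $\Spec R_v$, we have $\widehat\cH_v=\widehat\sC_v$ as algebras of operators on $\widehat A_v$.
\end{lemma}

\begin{proof}
If $h\in\cH_v$ acts by zero, its image has no generic subquotient. The image then maps to zero in every irreducible fiber $\Pi_t$, so $h=0$.

On $A_v$ we have $T_k=(c-1)/(1-\vartheta)+bs_k$ for a rational function $b$. The function $b'=(1-\vartheta)b$ is regular, since $T_k(1)$ is. The quadratic relation gives
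\[
b'\cdot s_k(b')=(c-\vartheta)(c-\vartheta^{-1}).
\]
So $b'$ is a unit times one of these two factors. The element $b's_k\in\cH_v$ induces maps $\Pi_{s_kt}\to\Pi_t$. At a general point of the divisor $\tau_k=\tau_{k+1}(1)$, any such map kills the generic constituent. Hence $b'$ is a unit times $y_{k+1}-q^ey_k$.

We have $T_k=T_k(1)-b(1-s_k)$. It follows that $\cH_v$ is generated by $A_v$ and the operators
\[
D_k=\begin{cases}
\dfrac{y_{k+1}-q^ey_k}{y_k-y_{k+1}}\,(1-s_k),&\text{if $\tau_k$ and $\tau_{k+1}$ lie in one twist class},\\[2mm]
s_k,&\text{otherwise}.
\end{cases}
\]

Now complete, and multiply $D_k$ on the left by the idempotent of an ordering $(\tau_j)$. If $\tau_k\simeq\tau_{k+1}$, then both $D_k$ and $\delta_k$ are the divided difference operator up to units on either side. Otherwise $D_k$ is a multiplication operator plus $us_k$. The function $u$ is a unit unless $\tau_k\simeq\tau_{k+1}(1)$, in which case it is a unit times $1-z_{k+1}/z_k$. Comparison with \eqref{eq:delta} and Lemma \ref{l:steinberg} finishes the proof.
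\end{proof}

By adjunction and Proposition \ref{p:comparison}, we have $\Hom(\Spr_v,\omega_{\Loc_v})=\Gamma(\Fl_v,\cO)=A_v$. Endomorphisms of $\Spr_v$ act on this space by precomposition.

\begin{proposition}\label{p:local}
The complex $R\End(\Spr_v)$ is concentrated in degree zero. The two actions on $A_v$ identify $\End(\Spr_v)^{\mathrm{op}}$ with $\cH_v$.
\end{proposition}

\begin{proof}
Trivialize $\omega$ on $\Fl_v$. By base change,
\[
R\End(\Spr_v)=\Gamma(\Fl_v\times_{\Loc_v}\Fl_v,\ \omega),
\]
and a section $\gamma$ acts on $A_v$ by $f\mapsto\pr_{1*}(\gamma\cdot\pr_2^*f)$. Proposition \ref{p:comparison} and Lemma \ref{l:steinberg} apply at every closed point of $\Spec R_v$. They show that after completion the complex lies in degree zero and acts faithfully, with image $u\,\widehat\sC_v$. Here $u\in\widehat A_v^\times$ compares two trivializations of $\omega$. This image is $\widehat\sC_v=\widehat\cH_v$. Two $R_v$-submodules of $\End_{R_v}(A_v)$ with the same completions are equal.
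\end{proof}

Since there are no derived endomorphisms, $\Spr_v$ is a right $\cH_v$-module in the category of ind-coherent sheaves.

\begin{definition}
On the component of $\Loc_v$ over $\Spec R_v$, we set $\fA_v=\Spr_v\otimes_{\cH_v}\Pi_v$.
\end{definition}

Then $\Hom_{G_v}(\Pi_v,\fA_v)=\Spr_v$. The $\cH_v$-module $\Pi_v^{K_v}$ is finitely generated and projective, so $\fA_v^{K_v}$ is a direct summand of a finite sum of copies of $\Spr_v$.

\begin{remark}
Let $\fA'$ be any sheaf with an action of $G_v$ in the given block. Suppose that $\Hom_{G_v}(\Pi_v,\fA')\simeq\Spr_v$ linearly over $A_v$, that $\fA'_\psi\simeq\omega$, and that the resulting map $(\Pi_v)_\psi\to\Hom(\Spr_v,\omega)$ is bijective. By Proposition \ref{p:local}, this determines the action of $\cH_v$ on $\Spr_v$ up to conjugation by a unit of $A_v$. Hence $\fA'\simeq\fA_v$. These conditions are the compatibility with parabolic induction, the Whittaker normalization, and an instance of the full faithfulness required of the local sheaves in \cite{Hel23,Zhu20,BCHN24}, up to the convention $\rho\mapsto\rho^\vee$.
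\end{remark}

\section{Eisenstein series and the main theorem}\label{s:eisenstein}

\subsection{The automorphic Whittaker model}

By \ref{f:laf}, a point of $\Spec A$ is a sequence $\pi=(\pi_1,\dots,\pi_r)$ of cuspidal automorphic representations. Let $I(\pi)$ be the space of $K^S$-invariants in the induced representation of $G(\AA)$. These spaces are the fibers of the $A[G_S]$-module $\cI$ of Paley--Wiener sections \cite[II.1]{MW95}. The pullback of $\cI$ along the \'etale map $z\mapsto(\pi_jz_j^{\deg})$ is the representation of $G_S$ induced from $\boxtimes_j\pi_{j,S}z_j^{\deg}$.

Let $\theta:\cI\to M$ be the pseudo-Eisenstein map, and let $M_R$ be its image. For $\Phi\in\cI$, define a rational section $c(\Phi)$ by
\[
c(\Phi)(\pi)=\sum_{w\in S_r}\mathrm{Int}(w,w^{-1}\pi)\,\Phi(w^{-1}\pi),
\]
where $\mathrm{Int}$ denotes the global intertwining operators. The scalar product formula \cite[II.2.1]{MW95}, integrated over central characters, says that the spaces $M_R$ are mutually orthogonal and that
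\begin{equation}\label{eq:scalar}
\langle\theta\Phi,\theta\Phi'\rangle=\int\bigl\langle c(\Phi)(\pi^*),\Phi'(\pi)\bigr\rangle\,d\pi .
\end{equation}
Here $\pi^*$ is the Hermitian dual, and $d\pi$ is a Haar measure on a translate of the unitary locus far in the positive cone.

\begin{lemma}\label{l:decomposition}
We have $M=\bigoplus_RM_R$ and $\ker\theta=\ker c$.
\end{lemma}

\begin{proof}
If $c(\Phi)=0$, then $\theta\Phi$ has norm zero by \eqref{eq:scalar}. If $\theta\Phi=0$, then the integral vanishes for all $\Phi'$, so $c(\Phi)=0$.

Suppose that the $M_R$ do not span $M$. Then at some level $K$ there is a nonzero function $f$, with no growth condition, that is orthogonal to all of them. Let $P$ be a minimal standard parabolic subgroup for which the constant term $f_P$ is nonzero. Then $f_P$ is cuspidal. By Harder's theorem \cite[I.2.9]{MW95}, its support is compact modulo the center of the Levi subgroup. Fix the degrees of the determinants of the blocks so that the restriction $\varphi$ of $f_P$ to these degrees is nonzero. The function $\varphi$ is cuspidal and compactly supported, so it is a finite sum of Fourier transforms of Paley--Wiener sections. Its pseudo-Eisenstein series pairs with $f$ to give $\|\varphi\|^2\ne0$, a contradiction.
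\end{proof}

Since $c$ is $R$-linear, $M_R$ is an $R$-module. By \ref{f:laf}, the Bernstein center at $v\in S$ acts on it through $R_v\to R$. The Hecke algebra at $y\notin S$ acts through its Satake map to $R$.

Choose a diagonal element $d\in G(\AA^S)$ such that $\psi(d\,\cdot\,d^{-1})$ is unramified outside $S$. Let $J(\Phi)(\pi)$ be the $\psi$-Whittaker coefficient at $d$ of the Eisenstein series of $\Phi(\pi)$. Shahidi's formula \cite{CS80,Sha10} (see \cite{Lom15} for function fields) gives
\[
J(\Phi)=J_S(\Phi)\prod_{j<k}L^S(1,\pi_k\times\pi_j^\vee)^{-1}.
\]
Up to a unit, $J_S$ is the product of the Jacquet integrals at $S$. These are regular and nonzero on every fiber, so $J_S$ induces an isomorphism $\cI_\psi\simeq A$. The functional equation of Eisenstein series gives $J(c(\Phi))=\tr_{A/R}J(\Phi)$.

We may therefore define an $R$-linear Whittaker functional $\lambda$ on $M_R$ by
\begin{equation}\label{eq:lambda}
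\lambda(\theta\Phi)=J(c(\Phi))\prod_{j\ne k}L^S(1,\pi_j\times\pi_k^\vee)=\tr_{A/R}\bigl(L\cdot J_S(\Phi)\bigr),
\end{equation}
where $L=\prod_{j<k}L^S(1,\pi_j\times\pi_k^\vee)$. By \eqref{eq:order}, near the point $a$ over $\sigma$ the function $L$ is a unit times $\prod_{j<k}(1-z_j/z_k)^{d_{a_ja_k}}$. Comparing with \eqref{eq:pushforward}, we find a unit $u\in\widehat A^\times$ such that
\begin{equation}\label{eq:trace_is_push}
\tr_{A/R}(Lg)=p_*(ug)\qquad\text{for all }g\in\widehat A .
\end{equation}
This holds at every $\sigma$, so $\lambda$ takes values in $R$.

A map $\xi:\Pi_S\to M_R$ induces a map $\xi_\psi$ on $(\Pi_S)_\psi=A_S$. We obtain a map of right $\cH_S$-modules
\[
\Wh^{\mathrm{aut}}:\Hom_{G_S}(\Pi_S,M_R)\longrightarrow\Hom_{R_S}(A_S,R),\qquad\xi\longmapsto\lambda\circ\xi_\psi .
\]

\begin{proposition}\label{p:automorphic}
The map $\Wh^{\mathrm{aut}}$ is injective. The completion of its image at $\sigma$ is spanned by the maps $p_*\circ g\circ\kappa^*\circ h$ with $g\in\widehat A$ and $h\in\widehat\cH_S$.
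\end{proposition}

\begin{proof}
Suppose that $\lambda$ vanishes on the image of $\xi$, and let $\theta\Phi$ lie in this image. By \eqref{eq:lambda}, for general $\pi$ the functional $J$ vanishes on all $G_S$-translates of $c(\Phi)(\pi)$. For general $\pi$, the representation $I(\pi)$ is irreducible and $J$ is nonzero on it. So $c(\Phi)=0$, and $\xi=0$ by Lemma \ref{l:decomposition}.

Let $\pi$ be a point over $\sigma$. Each $\pi_{j,v}$ is generic. By \ref{f:laf}, its cuspidal support is given by the composition series used to define $\kappa$. The weights in this series are nondecreasing, so $\pi_{j,v}$ is a quotient of the corresponding induced representation. Twisting and inducing in stages, we obtain surjections
\[
\widehat A\otimes_{\kappa^*,A_S}\Pi_S\xrightarrow{\ \varphi\ }\widehat A\otimes_A\cI\xrightarrow{\ \theta\ }\widehat R\otimes_RM_R .
\]
The representation $\Pi_S$ is finitely generated and projective. Hence the completion of $\Hom_{G_S}(\Pi_S,M_R)$ is spanned by the maps $\theta\circ\varphi\circ(g\otimes h)$ with $g\in\widehat A$ and $h\in\cH_S$.

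On Whittaker coinvariants, $\varphi$ is a surjection between free $\widehat A$-modules of rank one. So it is multiplication by a unit $u'$. By \eqref{eq:lambda} and \eqref{eq:trace_is_push}, the image of $\theta\circ\varphi\circ(g\otimes h)$ under $\Wh^{\mathrm{aut}}$ is $p_*\circ(uu'g)\circ\kappa^*\circ h$. Replacing $\cH_S$ by its completion does not change the span, since scalars from $\widehat R_S$ can be absorbed in $g$.
\end{proof}

\subsection{The comparison}

\begin{theorem}\label{t:main}
On the component over $\Spec R$, the complex $\Gamma(\Loc^{\fl},\omega)$ is a finitely generated torsion-free $R$-module in degree zero. There is an isomorphism of $R\otimes\cH_S^{\mathrm{op}}$-modules
\begin{equation}\label{eq:main}
\Gamma(\Loc^{\fl},\omega)\simeq\Hom_{G_S}(\Pi_S,M_R).
\end{equation}
Consequently, there is an isomorphism of $R[G_S]$-modules $\Gamma(\Loc,\res^!\fA_S)\simeq M_R$.
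\end{theorem}

\begin{proof}
By Propositions \ref{p:comparison} and \ref{p:good}, the complex lies in degree zero, it is finitely generated, and its completion at any $\sigma$ is $\widehat\sK(\cY)$. By base change, it equals $\Gamma(\Loc,\res^!\Spr_S)$.

An element $f\in A_S=\Hom(\Spr_S,\omega)$ induces a map from this module to $\Gamma(\Loc,\omega)\simeq R$, namely $m\mapsto\pr_*(fm)$. This defines
\[
\Wh^{\mathrm{spec}}:\Gamma(\Loc^{\fl},\omega)\longrightarrow\Hom_{R_S}(A_S,R).
\]
It is $\cH_S$-linear by Proposition \ref{p:local}. Its completion at $\sigma$ is the completion of $\Wh$, up to a unit of $\widehat R$. By Proposition \ref{p:injective}, $\Wh^{\mathrm{spec}}$ is injective, and its source is therefore torsion-free.

By Proposition \ref{p:generation}, Lemma \ref{l:hecke} and Proposition \ref{p:automorphic}, the images of $\Wh^{\mathrm{spec}}$ and $\Wh^{\mathrm{aut}}$ have the same completion at every $\sigma$. They are submodules of one finitely generated $R$-module, so they are equal. This proves \eqref{eq:main}.

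Finally, apply $-\otimes_{\cH_S}\Pi_S$ to \eqref{eq:main}. The left side becomes $\Gamma(\Loc,\res^!\fA_S)$. The right side becomes $M_R$, because $M_R$ lies in the block of which $\Pi_S$ is a projective generator.
\end{proof}

Theorem \ref{t:intro_main} follows by taking invariants and summing over $R$. The Hecke operators outside $S$ act on both sides through the same elements of $R$.

Only the block of the unramified principal series has vectors fixed by an Iwahori subgroup. On this block, $\Hom_{G_v}(\Pi_v,-)$ is the Jacquet module by second adjointness, and so it is the functor of Iwahori invariants. Thus \eqref{eq:main} gives Corollary \ref{c:intro_iwahori}.

\section{Spaces of eigenforms}\label{s:eigen}

Let $K=K^SK_S$ be as in Theorem \ref{t:intro_main}. The space of all functions on $G(F)\backslash G(\AA)/K$ is dual to $M^{K_S}$. Transposing the Hecke operators inverts the Satake parameters. By Lemma \ref{l:decomposition}, every nonzero simultaneous eigenspace of the Hecke operators outside $S$ is therefore one of the $\Eig_\sigma(K)$.

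\begin{theorem}\label{t:eigen}
For every $\sigma$, the space $G_0(Y_\sigma)\otimes E$ is a right $\cH_S$-module, and
\[
\Eig_\sigma(K)^*\simeq\bigl(G_0(Y_\sigma)\otimes E\bigr)\otimes_{\cH_S}\Pi_S^{K_S},
\]
compatibly with the Hecke operators at $S$. If $K_v$ is an Iwahori subgroup and $\sigma$ has unipotent monodromy at every $v\in S$, then $\dim\Eig_\sigma(K)=\rk G_0(Y_\sigma)$.
\end{theorem}

\begin{proof}
We first check that the Hecke eigenvalues outside $S$ cut out the reduced point $\sigma$ in $\fX$. They separate points, since a semisimple representation is determined by the characteristic polynomials of the $\Fr_y$.

Let $\partial$ be a tangent vector at $\sigma$ that kills the functions $\tr(\Fr_y^m)$ for all $y\notin S$ and $m\in\ZZ$. View it as a derivation of $\cO(H)^H$ at $1$, and write $(h_i)$ for an element of $H$. Then $P_i(d)=\partial\tr(h_i^d)$ is a polynomial in $d$, and
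\[
\sum_iP_i(m\deg y)\,\tr\sigma_i(\Fr_y^m)=0 .
\]
This is an exponential polynomial in $m$. Hence $\sum_in_{i,y,\beta}P_i=0$ for all $y$ and $\beta$, where $n_{i,y,\beta}$ is the multiplicity of $\beta$ as an eigenvalue of $\sigma_i(\Fr_y)$. If some $P_i$ were nonzero, this linear system would have a nonzero integral solution. That would give two different semisimple representations with the same characteristic polynomials. So all $P_i$ vanish, and $\partial=0$.

It follows that $\Eig_\sigma(K)^*$ is the fiber of $M_R^{K_S}$ at $\sigma$. By Theorem \ref{t:main}, the fiber of $\Hom_{G_S}(\Pi_S,M_R)$ is $\sK(Y_\sigma/H)\otimes_{\cO(H)^H}E$. Since $H$ is a product of general linear groups, Merkurjev's theorem \cite{Mer98} identifies this with $G_0(Y_\sigma)\otimes E$. Both claims follow.
\end{proof}

\begin{example}[General position]
Take Iwahori level at $S$, and let $\sigma$ be a sum of $n$ everywhere unramified characters in general position. The quiver has no arrows, and the local characters are distinct. So $Y_\sigma$ consists of $(n!)^{|S|}$ points. For $n=2$, this is the number of double cosets that appears in the formula of \cite{KZ26b} for tame Borel ramification.
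\end{example}

\begin{example}[Rank two]
Let $n=2$, let $K_S$ be arbitrary, and let $\Spec R$ consist of reducible representations. The module $M_R^{K_S}$ is finitely generated and torsion-free on a smooth surface, so it is locally free outside a finite set. Multiplying functions by $z^{\deg\det}$ shows that this set is stable under twisting. It is therefore empty. Thus $\dim\Eig_\sigma(K)$ is constant on $\Spec R$, with no exceptional eigenvalues.
\end{example}

\begin{example}[A jump at a zero of the zeta function]\label{ex:jump}
Let $n=3$, let $S=\{x\}$ with $\deg x=1$, and take Iwahori level. Let $\beta$ be an eigenvalue of Frobenius on $H^1(X_{\overline\FF_q},E)=H^1(\bar U,E)$, of multiplicity $m$. Put
\[
\sigma=E\oplus\beta^{-\deg}\oplus E(1).
\]
The quiver has $m$ arrows from the first summand to the second, $m$ arrows from the second to the third, and no others. So $Z_\sigma=E^m\times E^m$. The monodromy at $x$ can only map the first summand to the third. By $H$-equivariance, it is a bilinear form $\nu$ on $Z_\sigma$.

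At a nonzero point $\rho$ of $Z_\sigma$ there is no nonzero map $\rho\to\rho(1)$. By Lemma \ref{l:vanishing}, the derived zero locus of $\nu$ is smooth away from the origin. Thus $\nu$ is nondegenerate.

A local composition series is an ordering of the three characters. The three orderings in which $E(1)$ precedes $E$ are always stable. The other three are stable only if $\nu=0$. So $Y_\sigma$ consists of three affine spaces and three quadric cones. The group $G_0$ of such a cone has rank two: a rational basis is given by the cone itself and a maximal isotropic subspace. Therefore
\[
\dim\Eig_\sigma(K)=3\cdot1+3\cdot2=9,
\]
while the dimension at a general point of the same component is $6$.
\end{example}

\end{document}
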